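\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\enc}{\mathrm{enc}}
\newcommand{\uncut}{\mathrm{uncut}}
\newcommand{\lp}{\mathrm{loop}}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\title{Estimating Edit Distance with Block Moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much two parties must communicate to estimate the edit distance with block moves between their $n$-bit documents. This distance governs the cost of document exchange and directory reconciliation. An embedding of Cormode and Muthukrishnan from 2002 gives an $O(\log n\log^* n)$-approximation using polylogarithmically many bits, and leaves open whether a constant factor is possible. We show that it is not. Every randomized protocol with approximation factor $\alpha$ uses $n^{\Omega(1/\alpha^2)}/\poly(\alpha)$ bits, however many rounds it takes. We also determine the optimal distortion for embedding this distance into $\ell_1$, which is $\Theta(\log n)$.
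\end{abstract}

\section{Introduction}

In document exchange, Alice holds a string $a$, Bob holds a similar string $b$, and Bob must learn $a$. A natural measure of similarity is the \emph{edit distance with block moves}, which charges one unit for inserting, deleting or substituting a character, and one unit for relocating a substring of any length. Mitzenmacher and Morgan \cite{MM18} showed that synchronizing whole directories of files reduces to document exchange under this distance. They also gave a multi-round protocol that uses $O(k\log n)$ bits when the distance is at most $k$.

Such protocols take $k$ as a parameter, and the parties rarely know it. For Hamming distance this is no obstacle, because a logarithmic size sketch estimates the distance within a constant factor. The same task for distances with block operations goes back to Cormode, Paterson, Sahinalp and Vishkin \cite{CPSV00}. The standard solution is the embedding into $\ell_1$ of Cormode and Muthukrishnan \cite{CM07}, which loses a factor of $O(\log n\log^* n)$. Is any unbounded loss necessary? We know of no earlier result that excludes a constant distortion embedding, or a constant factor estimate from $O(\log n)$ bits.

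We answer the question for protocols and for embeddings. Our main result, in Section~\ref{sec:comm}, is that approximating the distance within a factor $\alpha$ requires $n^{\Omega(1/\alpha^2)}/\poly(\alpha)$ bits, even with unlimited interaction. Every constant factor therefore costs polynomial communication, and polylogarithmic communication forces $\alpha=\Omega(\sqrt{\log n/\log\log n})$.

The proof turns a graph into two directories. They are close if the graph is bipartite, and they are a factor $\Omega(L)$ further apart if it is far from bipartite. Each document describes a neighborhood of radius about $L$ in the graph. This creates a difficulty: if the edges are divided between Alice and Bob, neither can write down a document. We solve it with a product of $O(L^2)$ graphs, in each of which Alice's edges lie far from Bob's, and a hybrid argument in which only one factor is secret at a time.

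Our second result, in Section~\ref{sec:embed}, is that the optimal $\ell_1$ distortion is $\Theta(\log n)$. The lower bound comes from a constant distortion embedding of planar earth mover distance into edit distance with block moves.

\subsection{Related Work}

Estimators and embeddings for distances with block operations were developed in \cite{CPSV00,MS00,CM07}. Protocols for exchanging documents under block moves appear in \cite{IMS05,MM18,CJLW19}. Verbin and Yu \cite{VY11} proved polynomial one-pass streaming bounds for rearrangement distances on permutations, for approximation factors close to one.

For edit distance without moves, Andoni and Krauthgamer \cite{AK10} showed that a constant factor estimate needs $\Omega(\log n/\log\log n)$ bits. Its $\ell_1$ distortion was recently shown to be $\exp(\Theta(\sqrt{\log n\log\log n}))$ \cite{OAI26}. These results do not carry over to block moves, which can make distant strings close.

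Our construction borrows from several areas. The substitutions in Section~\ref{sec:gadget} are a combinatorial form of Penner's construction of pseudo-Anosov maps \cite{Pen88}; see Liechti and Strenner \cite{LS18} for the nonorientable case, which is the relevant one here. No topology is needed to read our proofs. We use the cycle-finding argument of Goldreich and Ron \cite{GR02}, the commutator trick of Barrington \cite{Bar89} and Ben-Or and Cleve \cite{BC92}, and the replacement product \cite{RVW02}. Our distortion lower bound relies on the theorem of Gartland and Ostrovskii \cite{GO26} for planar earth mover distance, which sharpens that of Naor and Schechtman \cite{NS07}. The matching upper bound is the argument of \cite{CM07} with randomized parsing \cite{MSU97,Jez16} in place of deterministic parsing.

\section{Preliminaries}

We write $\Delta(a,b)$ for the edit distance with block moves. A protocol \emph{$\alpha$-approximates} $\Delta$ if, for all binary strings $a,b$ of length at most $n$, Bob outputs a number in $[\Delta(a,b),\alpha\Delta(a,b)]$ with probability at least $2/3$. Protocols have public randomness and unlimited computation, and their cost is the worst-case number of bits sent.

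\subsection{Directories and Block Matchings}

A \emph{directory} is a finite multiset of strings, called documents. We write $A+C$ for multiset union and $|A|$ for the number of documents. A \emph{block matching} of directories $A$ and $B$ cuts all their documents into pieces and pairs some pieces of $A$ with equal pieces of $B$. Every unpaired piece must be a single letter. The cost is the number of pairs plus the number of unpaired letters, and $\delta(A,B)$ denotes the least cost.

To turn a directory into a binary string, we first concatenate its documents in sorted order, much as in \cite{MM18}. We then name the letters by bit strings of a common length, and replace the letter named $u_1\cdots u_t$ by the codeword $110\,u_10\,u_20\cdots u_t0$. Call the result $\enc(A)$. The following elementary facts are proved in Appendix~\ref{app:match}.

\begin{lemma}\label{lem:delta}
For all strings $a$ and $b$, $\Delta(a,b)\le\delta(a,b)\le3\Delta(a,b)+1$.
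\end{lemma}

\begin{lemma}\label{lem:enc}
Let $A,B,C$ be directories, let $N=|A|+|B|$, and let $\Delta=\Delta(\enc(A+C),\enc(B+C))$. Then $\delta(A,B)\le9\Delta+3N+5$. If $A$ and $B$ have a block matching with $k$ pairs and no unpaired letters, then $\Delta\le k+N+1$.
\end{lemma}

Neither bound depends on $C$. This will let us hide $A$ and $B$ among many shared documents.

\subsection{Signed Permutations}

A \emph{signed permutation} of a finite set $\Omega$ is a permutation of $\Omega\times\{\pm1\}$ that commutes with flipping the sign. We identify it with the corresponding signed permutation matrix acting on $\mathbb R^\Omega$. Unmarked norms are Euclidean norms or operator norms. A list $g_1,\ldots,g_t$ of signed permutations is \emph{balanced} if some $\phi\in\{\pm1\}^\Omega$ is fixed by all of them. It has \emph{gap} $\gamma$ if $\sum_i\|g_if-f\|^2\ge\gamma\|f\|^2$ for every $f\in\mathbb R^\Omega$.

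\subsection{Known Results}

The communication lower bound uses two known theorems, together with the existence of constant degree expanders.

\begin{theorem}[Lifting with inner product \cite{CFKMP21}]\label{thm:lift}
Let $F$ be a partial Boolean function on $\{0,1\}^t$ with bounded-error randomized query complexity $q$. There is $\beta=O(\log t)$ for which the following holds. If Alice holds $u_1,\ldots,u_t\in\mathbb F_2^\beta$ and Bob holds $u'_1,\ldots,u'_t\in\mathbb F_2^\beta$, then computing $F(\langle u_1,u'_1\rangle,\ldots,\langle u_t,u'_t\rangle)$ with bounded error requires $\Omega(q)-O(1)$ bits.
\end{theorem}

\begin{theorem}[Ramanujan graphs \cite{LPS88}]\label{thm:lps}
For every prime $q\equiv1\pmod{52}$ there is a $14$-regular graph on $q(q^2-1)/2$ vertices with girth $\Omega(\log q)$ and least adjacency eigenvalue at least $-2\sqrt{13}$.
\end{theorem}

The distortion lower bound uses two more. Let $c_1(X)$ be the least distortion of an embedding of the metric space $X$ into $L_1$; for finite $X$, this is also its least distortion in $\ell_1$. Let $\mathrm{TC}_M$ be the space of real functions on $\{0,\ldots,M-1\}^2$ that sum to zero. The norm of such a function is the least cost of transporting its positive part to its negative part, with $\ell_1$ distances on the grid.

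\begin{theorem}[\cite{GO26}; see also Theorem 1.1 of \cite{GORY26}]\label{thm:tc}
$c_1(\mathrm{TC}_M)=\Omega(\log M)$.
\end{theorem}

\begin{theorem}[Discretization \cite{GNS12}]\label{thm:net}
There is a constant $\kappa>0$ with the following property. If $X$ is a normed space of dimension $t$ and $\epsilon\le\kappa t^{-5/2}$, then every maximal $\epsilon$-separated subset $\mathcal N$ of its unit ball satisfies $c_1(\mathcal N)\ge c_1(X)/2$.
\end{theorem}

\section{Multi-Round Communication Lower Bound}\label{sec:comm}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all $n\ge1$ and $\alpha\ge1$, every protocol that $\alpha$-approximates edit distance with block moves uses at least $c\,\alpha^{-4}\,n^{c/\alpha^2}$ bits.
\end{theorem}

Alice and Bob can simulate a streaming algorithm by passing its memory back and forth, so the theorem has the following consequence.

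\begin{corollary}
Approximating $\Delta$ within any fixed constant requires $n^{\Omega(1)}$ bits. A protocol using $\poly(\log n)$ bits has approximation factor $\Omega(\sqrt{\log n/\log\log n})$. The same statements hold for the product of the space and the number of passes of a streaming algorithm that reads $a$ followed by $b$.
\end{corollary}

The proof rests on three lemmas. The first converts graphs into directories. A \emph{tripartite $D$-graph} is a multigraph $G=(V,E)$, properly colored by $\Z_3$, in which each vertex has exactly $D$ edges to each of the other two colors. Each vertex has $2D$ \emph{ports} in a fixed cyclic order, and an edge is a pair of ports. The \emph{$r$-neighborhood} of $v$ is the set of edges with an endpoint at distance less than $r$ from $v$. Let $\uncut(G)$ be the least number of edges whose removal makes $G$ bipartite.

\begin{lemma}\label{lem:gadget}
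Fix $D$. For every tripartite $D$-graph $G$ and every $L\ge12$, there are directories $A_G$ and $B_G$ over the alphabet of ports with the following properties.
\begin{enumerate}
\item They have $5|E|$ documents in total, each of length $2^{O(L)}$. Each vertex contributes $5D$ of the documents, and its contribution is determined by its $(L+1)$-neighborhood.
\item If $G$ is bipartite, they have a block matching with at most $4|E|$ pairs and no unpaired letters.
\item $\delta(A_G,B_G)=\Omega(L\cdot\uncut(G))$.
\end{enumerate}
\end{lemma}

The second lemma supplies a hard communication problem. In \textsc{Balance}, Alice holds signed permutations $\mathsf a_1,\ldots,\mathsf a_{15}$ of a set $\Omega$ and Bob holds signed permutations $\mathsf b_1,\ldots,\mathsf b_{15}$. Let $g_i=\mathsf b_i\mathsf a_i\mathsf b_i\mathsf a_i$. In a \emph{yes instance} the list $g_1,\ldots,g_{15}$ is balanced, and in a \emph{no instance} it has gap $1$.

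\begin{lemma}\label{lem:balance}
There is a constant $c_0>0$ such that for every sufficiently large $K$ and every $\eta\in(0,1)$ the following holds. There are a set $\Omega$ of size at most $K$, a distribution $\mu_{\rm yes}$ on yes instances, and a distribution $\mu_{\rm no}$ on no instances, such that any protocol whose acceptance probabilities under the two distributions differ by at least $\eta$ uses $\Omega(\eta^2K^{c_0})$ bits.
\end{lemma}

The third lemma combines many instances of \textsc{Balance} into one graph.

\begin{lemma}\label{lem:product}
There is a constant $D$ with the following property. Let $L\ge12$ and $|\Omega|\le K$. For some $m=O(L^2)$, each $m$-tuple of \textsc{Balance} instances on $\Omega$ can be assigned a tripartite $D$-graph $G$, on a fixed set of $(KL)^{O(m)}$ vertices and their ports, so that:
\begin{enumerate}
\item If all $m$ instances are yes instances, then $G$ is bipartite.
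\item If all $m$ instances are no instances, then $\uncut(G)=\Omega(|E|)$.
\item The $(L+1)$-neighborhood of a vertex $v$ depends on the $i$th instance only through one value of one of the permutations $\mathsf a_t^{\pm1},\mathsf b_t^{\pm1}$. The permutation and its argument are determined by $v$ and $i$.
\end{enumerate}
\end{lemma}

We prove Lemmas~\ref{lem:gadget} and~\ref{lem:product} below and Lemma~\ref{lem:balance} in Appendix~\ref{app:balance}. First we deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose a protocol of cost $s$ gives an $\alpha$-approximation. Take $L=\Theta(\alpha)$ with a sufficiently large constant, and take $m=O(\alpha^2)$ from Lemma~\ref{lem:product}. Apply Lemma~\ref{lem:balance} with $\eta=1/(4m)$ and a value of $K$ chosen below.

An $m$-tuple of instances determines a graph $G$, and hence directories $A_G,B_G$ with $N=5|E|$ documents in total. Let $\mathcal U$ be the set of documents that arise from any tuple. Each vertex has at most $(2K)^m$ possible neighborhoods, so $|\mathcal U|\le N(2K)^m$. We view directories as vectors of multiplicities in $\Z^{\mathcal U}$ and put $z=A_G-B_G$.

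Let $Q=100mN$, draw $C$ uniformly from $\{Q,\ldots,2Q-1\}^{\mathcal U}$, and consider the strings
\begin{equation}\label{eq:ideal}
a=\enc(C+z),\qquad b=\enc(C).
\end{equation}
These encode $A_G$ and $B_G$ together with the common directory $C-B_G$, so Lemma~\ref{lem:enc} applies. If all instances are yes instances, then $\Delta(a,b)\le10|E|$. If all are no instances, then
\[9\Delta(a,b)\ge\Omega(L|E|)-15|E|-5,\]
and our choice of $L$ gives $\Delta(a,b)>10\alpha|E|$. Say that the protocol \emph{accepts} if its estimate is at most $10\alpha|E|$.

Draw the instances independently, the first $i$ from $\mu_{\rm no}$ and the rest from $\mu_{\rm yes}$. Let $p_i$ be the probability of accepting \eqref{eq:ideal}. We have $p_0\ge2/3$ and $p_m\le1/3$, so $p_{i-1}-p_i\ge1/(3m)$ for some $i$.

We now give a protocol for \textsc{Balance}. Alice and Bob use their input as the $i$th instance. They publicly draw the earlier instances from $\mu_{\rm no}$ and the later ones from $\mu_{\rm yes}$. By part 3 of Lemma~\ref{lem:product}, each vertex can be assigned in advance to a player who knows its whole neighborhood, and hence its documents. Thus $z=z_A+z_B$, where Alice knows $z_A$, Bob knows $z_B$, and both vectors have $\ell_1$ norm at most $N$. They publicly draw $C'$ from the same distribution as $C$, and run the estimation protocol on
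\[\enc(C'+z_A)\qquad\text{and}\qquad\enc(C'-z_B).\]
This is the pair \eqref{eq:ideal} with $C=C'-z_B$. That vector is within total variation distance $N/Q=1/(100m)$ of its intended distribution. The acceptance probabilities under $\mu_{\rm yes}$ and $\mu_{\rm no}$ therefore differ by at least $1/(3m)-2/(100m)\ge\eta$. Announcing the answer takes one more bit, so Lemma~\ref{lem:balance} gives
\[s+1=\Omega(K^{c_0}/\alpha^4).\]

All the strings above have length at most $|\mathcal U|\cdot3Q\cdot2^{O(L)}\cdot O(\log N)\le(K\alpha)^{c'\alpha^2}$ for a constant $c'$. Set $K=\lfloor n^{1/(2c'\alpha^2)}\rfloor$. If $K\ge\alpha$ and $K$ is large enough for Lemma~\ref{lem:balance}, then the strings have length at most $n$, and the theorem follows since $s\ge1$. Otherwise, for small enough $c$, the claimed bound is below one bit.
\end{proof}

\subsection{From Graphs to Directories}\label{sec:gadget}

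We now prove Lemma~\ref{lem:gadget}. The documents are produced by $L$ rounds of substitution. A proper $2$-coloring of $G$ tells us how to match them with few cuts. In the other direction, we use a block matching to read off a $2$-coloring at each of about $L$ length scales. Each piece of the matching introduces errors at only a constant number of scales on average. Constants in this subsection may depend on $D$.

For a port $x$, let $e(x)$ be its edge, let $\iota x$ be the other port of that edge, and let $\rho x$ be the next port at the same vertex. Put $\tau x=\iota\rho x$. A port has the color of its vertex. A \emph{walk} is a word in which each letter $x$ is followed by $\rho x$, a \emph{straight step}, or by $\tau x$, a \emph{turn}. Equivalently, the letter after $x$ is either port of the edge $e(\rho x)$. A straight step keeps the color and a turn changes it.

Let $\lp(x)=x\,(\rho x)\cdots(\rho^{2D-1}x)$. For an integer $j$, read as a color modulo $3$, the \emph{twist} $T_j$ is the substitution
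\[T_j(x)=\begin{cases}\lp(\iota x)\,x&\text{if $\iota x$ has color $j$,}\\ x&\text{otherwise.}\end{cases}\]
It maps walks to walks, and all the letters it inserts have color $j$.

\begin{lemma}\label{lem:twist}
Let $U$ be a composition of twists. There are words $P_U(e)$, one for each edge, such that for every port $x$:
\begin{enumerate}
\item $U(x)$ ends with $x$;
\item $U(x\,\tau x)=P_U(e(x))\,x\,\tau x$;
\item if $w$ is an infinite walk starting with $x$, then $U(w)$ starts with $P_U(e(x))\,x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is immediate. For a single twist $T_j$, let $P_{T_j}(e)$ be $\lp(y)$ if $e$ has a port $y$ of color $j$, and the empty word otherwise.

If $x$ does not have color $j$, then $T_j(x)=P_{T_j}(e(x))\,x$ and $T_j(\tau x)=\tau x$, which gives parts 2 and 3. If $x$ has color $j$, then
\[T_j(x\,\tau x)=x\,\lp(\rho x)\,\tau x=\lp(x)\,x\,\tau x.\]
In this case $T_j$ also lengthens the initial straight run of $w$ by $2D$ letters, unless that run is infinite. Either way $T_j(w)$ starts with $\lp(x)\,x$.

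The general case follows by induction, with $P_{U\circ T_j}(e)=U(P_{T_j}(e))\,P_U(e)$.
\end{proof}

Let $\sigma_j=T_1\circ\cdots\circ T_j$ and $P_j=P_{\sigma_j}$. The directories are
\[A_G=\{\sigma_L(x):x\text{ a port}\},\qquad B_G=\{P_L(e):e\in E\}+\{x:x\text{ a port}\}.\]

Let $\ell_j$ and $M_j$ be the least and greatest values of $|\sigma_j(x)|$. By induction, $|\sigma_j(x)|$ depends only on the colors $(c,c')$ of $x$ and $\iota x$. In any three consecutive rounds, the length for $(c,c')$ grows by at least the sum of the two lengths with first color $c'$. Hence after six rounds each length is at least the sum of all six earlier lengths. It follows that
\begin{equation}\label{eq:growth}
\ell_{j+6}\ge\max(M_j,6\ell_j),\qquad M_{j+1}\le(2D+1)M_j.
\end{equation}
For $j\ge9$ put $r_j=\ell_{j-3}/2$. By \eqref{eq:growth}, we have $r_j\ge3$, $r_{j+6}\ge6r_j$ and $\sum_{i\le j}M_i=O(r_j)$.

For the analysis we place the documents inside two-way infinite words. For a port $x$, apply $\sigma_L$ to the walk $\cdots(\tau^{-1}x)\,x\,(\tau x)\cdots$, and call the result a \emph{line}. By Lemma~\ref{lem:twist}, both $\sigma_L(x)$ and $P_L(e(x))$ occur in this line, starting where the image of $x$ starts. We fix one such occurrence of each of these documents. Positions on a line are the gaps between letters.

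For each $j\le L$, a line is the image under $\sigma_j$ of its \emph{level $j$ walk} $(x_i)_{i\in\Z}$, which is obtained by applying only $T_{j+1}\circ\cdots\circ T_L$. The \emph{junction} $J_i$ is the position at which $\sigma_j(x_i)$ starts. We also put $J_i^+=J_i+|P_j(e(x_i))|$. The positions $J_i$ and $J_i^+$ are the \emph{marks} of level $j$.

\begin{lemma}\label{lem:marks}
For $1\le j\le L-3$, the level $j$ walk has no two consecutive letters of color $j$. If also $j\ge9$, then $J_i^+-J_{i+1}>r_j$ for all $i$. Moreover $J_{i+2}-J_i^+$ equals $2$ if $x_ix_{i+1}$ is a turn, and exceeds $r_j$ otherwise.
\end{lemma}

\begin{proof}
Suppose the level $j$ walk makes a straight step into a port $y$. Let $t,t'\in\{j+1,j+2,j+3\}$ represent the colors of $y$ and $\iota y$. We claim that $t<t'$. Just after $T_{t'}$ is applied, every $y$ is preceded by a letter of color $t'$. If $t'<t$, then any twist still to be applied before level $j$ has the third color. Such a twist creates no new $y$ and inserts nothing directly before one. So every step into $y$ would be a turn, which proves the claim. In particular $t\ne j+3$, which gives the first statement.

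By Lemma~\ref{lem:twist}, $|P_j(e(x_i))|=|\sigma_j(x_i)|+|\sigma_j(\tau x_i)|-2$. Therefore
\[J_i^+-J_{i+1}=|\sigma_j(\tau x_i)|-2>r_j,\qquad J_{i+2}-J_i^+=|\sigma_j(x_{i+1})|-|\sigma_j(\tau x_i)|+2.\]
This settles the case of a turn. For a straight step, let $y=x_{i+1}$, so that $\tau x_i=\iota y$. Put $h=t'-3$. By the claim, $h\in\{j-1,j\}$ and none of $T_h,\ldots,T_j$ has the color of $y$. Thus
\[\sigma_j(\iota y)=\sigma_{h-1}(\iota y),\qquad\sigma_j(y)=\sigma_{h-1}(\lp(\iota y))\,\sigma_{h-1}(y).\]
Hence $|\sigma_j(y)|-|\sigma_j(\iota y)|\ge\ell_{h-1}>r_j$.
\end{proof}

Next we show that two lines can agree for a long time only if their level $j$ walks agree.

\begin{lemma}\label{lem:sync}
Let $9\le j\le L-3$. There is $\kappa_j=O(r_j)$ for which the following holds. Take two lines, shifted arbitrarily, and use primes for the second. Let $[p,q]$ be a maximal interval on which they agree, and suppose $q-p\ge\kappa_j$. Then the level $j$ walks can be indexed so that, for some $i_-<i_+$, possibly infinite,
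\begin{itemize}
\item $x_i=x'_i$ for $i_-\le i<i_+$;
\item $J_i=J'_i$ and $e(x_i)=e(x'_i)$ for $i_-\le i\le i_+$;
\item $p=J_{i_-}$ and $q=J^+_{i_+}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa_h=1+(2D+2)\sum_{i<h}M_i$. We claim that for each $h\le j$, every interval of agreement of length $\kappa_h$ contains a common level $h$ junction other than its left endpoint. This is clear for $h=0$.

For $h>0$, find a common level $h-1$ junction within the last $\kappa_{h-1}$ letters. Since $\sigma_{h-1}(x)$ ends with $x$, the two lines can be parsed leftward from this junction in only one way. So the preceding $2D+2$ letters of their level $h-1$ walks agree. By Lemma~\ref{lem:marks}, a run of color $h$ at level $h-1$ consists of at most one level $h$ letter and one inserted loop. Thus one of these $2D+2$ letters has a color other than $h$. It must be the last letter of an image under $T_h$, so it is followed by a level $h$ junction in both lines. This proves the claim.

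Now start at a common level $j$ junction in $(p,q]$. The letters of the two walks just before it agree. Extend this agreement of the walks as far as possible in both directions to define $i_-$ and $i_+$. The first two items follow, because $e(x_i)=e(\rho x_{i-1})$. By part 1 of Lemma~\ref{lem:twist}, the lines differ just before $J_{i_-}$. By part 3, they agree up to $J_{i_+}^+$ and differ just after it.
\end{proof}

The last ingredient connects these words to $\uncut(G)$. Consider integer vectors with one basis vector $X_x$ for each port and one basis vector $Y_e$ for each edge. Define
\[R_x=X_x+X_{\tau x}-Y_{e(x)},\qquad Z=\sum_xX_x-\sum_eY_e.\]
Let $\Lambda$ be the set of integer combinations of the $R_x$, and let $\|\cdot\|_\Lambda$ denote $\ell_1$ distance to $\Lambda$. This satisfies the triangle inequality.

\begin{lemma}\label{lem:lattice}
$\uncut(G)\le4D\|Z\|_\Lambda$.
\end{lemma}

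\begin{proof}
Write $Z=\sum_xk_xR_x+W$ with integers $k_x$ and $\|W\|_1=\|Z\|_\Lambda$. Call a port $x$ \emph{good} if $W$ vanishes at the coordinates $X_{\tau x}$ and $Y_{e(\tau x)}$. For a good port these coordinates give
\[k_x+k_{\tau x}=1,\qquad k_{\tau x}+k_{\rho x}=1,\]
so $k_x=k_{\rho x}$. At most $2\|W\|_1$ vertices have a port that is not good. At every other vertex, $k$ is constant on the ports. The constants at two adjacent vertices of this kind sum to $1$. So the parity of $k$ properly $2$-colors what remains after we delete the $2D$ edges at each exceptional vertex.
\end{proof}

We can now complete the analysis.

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
For part 1, assign $\sigma_L(x)$ and $x$ to the vertex of $x$. If $e$ joins colors $c$ and $c+1$, assign $P_L(e)$ to its endpoint of color $c$. By induction, $\sigma_j(x)$ is determined by the $j$-neighborhood of the vertex of $x$. The word $P_L(e(x))$ is $\sigma_L(x)\sigma_L(\tau x)$ without its last two letters. This gives locality, and \eqref{eq:growth} gives the length bound.

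For part 2, let $S$ be the set of ports on one side of a bipartition. Then $\tau$ maps $S$ bijectively onto its complement, and each edge has exactly one port in $S$. Hence the $|E|$ identities
\[\sigma_L(x)\cdot\sigma_L(\tau x)=P_L(e(x))\cdot x\cdot\tau x\qquad(x\in S)\]
use every document exactly once. Each identity yields at most four pairs.

For part 3, take a block matching of cost $k$. Delete the one-letter documents $x$ from $B_G$ and leave their partners unpaired. This does not increase the cost, and every remaining piece lies on a line.

Fix a level $9\le j\le L-3$, and write $r=r_j$ and $M=M_j$. On each line, define a potential on the marks, up to an additive constant, by
\[\psi(J_{i+1})=\psi(J_i)+X_{x_i},\qquad\psi(J_i^+)=\psi(J_i)+Y_{e(x_i)}.\]
By Lemma~\ref{lem:marks}, the marks occur in the order $\cdots<J_{i+1}<J_i^+<J_{i+2}<\cdots$. So the potentials of consecutive marks differ by at most $3$ in $\ell_1$ norm. Consecutive marks are more than $r$ apart, except at a turn, where the potential changes by $R_{x_i}\in\Lambda$.

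Draw a single real $\xi$ uniformly from $[r/3,2r/3]$. For a position $g$ on a line, let $\Psi(g)$ be the potential of the last mark at or before $g+\xi$. The spacing of the marks gives:
\begin{equation}\label{eq:snap}
\text{if $g$ is within $r/3$ of a mark $J$, then }\Psi(g)-\psi(J)\in\Lambda.
\end{equation}
The \emph{weight} of a piece $[g,g']$ is $\Psi(g')-\Psi(g)$.

We first compute the total weight. Let $U=T_{j+1}\circ\cdots\circ T_L$, and for a word $w$ let $[w]$ be the sum of $X_x$ over its letters. Lemma~\ref{lem:twist} gives $P_L(e)=\sigma_j(P_U(e))P_j(e)$, and shows that both ends of every document are marks. By \eqref{eq:snap}, modulo $\Lambda$ the weights of the pieces of $\sigma_L(x)$ sum to $[U(x)]$, and those of $P_L(e)$ sum to $[P_U(e)]+Y_e$. Summing part 2 of Lemma~\ref{lem:twist} over all ports and dividing by two gives
\[\sum_x[U(x)]=\sum_e[P_U(e)]+\sum_xX_x.\]
Hence the total weight in $A_G$ minus the total weight in $B_G$ equals $Z$ modulo $\Lambda$.

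Define the \emph{error} of a pair to be $\|\cdot\|_\Lambda$ of the difference of its two weights, and the error of an unpaired letter to be $\|\cdot\|_\Lambda$ of its weight. We have shown that at each level the errors sum to at least $\|Z\|_\Lambda$. We claim that each pair or unpaired letter has expected error $O(1)$ in total over all levels. Let $t$ be its length.

First consider the levels at which $t<\max(\kappa_j,3M)$. For an unpaired letter these are all the levels. For a piece $[g,g']$, only $O(1)$ marks can lie in $(g+\xi,g'+\xi]$, and each does so with probability at most $3t/r$. The expected error is therefore $O(t/r_j)$. These levels have $r_j=\Omega(t)$, and the $r_j$ grow geometrically, so the errors sum to $O(1)$.

Now consider a pair and a level at which $t\ge\max(\kappa_j,3M)$. Shift the two lines so that the paired pieces both occupy $[g,g']$. Let $[p,q]\supseteq[g,g']$ be the maximal interval of agreement, which does not depend on $j$. Apply Lemma~\ref{lem:sync}, and call the marks $J_i,J_i^+$ with $i_-\le i\le i_+$ \emph{shared}. Choose the additive constants so that the two lines have equal potentials at all shared marks.

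Every point of $[p,q]$ is within $2M$ of a shared mark, and an interval of length $O(r)$ has $O(1)$ marks. So the error is always $O(1)$. Also, every mark of either line in $[p+M,q-2M]$ is shared, because $J_{i_--1}^+<J_{i_-+1}\le p+M$ and $J_{i_+}>q-2M$.

Consider the endpoint $g$, which is at least $3M$ from $q$. If $g-p\ge3M$, then $\Psi(g)$ is read from the same shared mark on both lines. If $g-p\le r/3$, then the two values of $\Psi(g)$ agree modulo $\Lambda$ by \eqref{eq:snap}, since $p$ is a shared mark. The same reasoning applies to $g'$ and $q$. Thus the error vanishes unless $g-p$ or $q-g'$ lies in $(r_j/3,3M_j)$. That happens at only $O(1)$ levels, which proves the claim.

Summing over the $L-11$ levels gives $(L-11)\|Z\|_\Lambda=O(k)$. Part 3 now follows from Lemma~\ref{lem:lattice}.
\end{proof}

\subsection{Separating the Players}

To prove Lemma~\ref{lem:product}, we first place long public paths between the steps that use the players' permutations. This reduces the gap to order $1/L^2$. We then restore a constant gap by running $O(L^2)$ instances in parallel.

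\begin{proof}[Proof of Lemma~\ref{lem:product}]
Let $\Pi$ be the graph made of $15$ directed cycles of length $16L$ that share a single vertex, the \emph{hub}. Given one instance, define signed permutations $h_1,\ldots,h_{15}$ of $\Omega\times\Pi$ as follows. The map $h_t$ advances the position in $\Pi$ by one step along cycle $t$, and fixes all points whose position is off that cycle. On steps number $2L$, $6L$, $10L$ and $14L$ after the hub, it also applies $\mathsf a_t$, $\mathsf b_t$, $\mathsf a_t$ and $\mathsf b_t$ respectively. Call these steps \emph{secret}. A full trip around cycle $t$ applies $g_t$. Let $h_0$ be the identity.

In a yes instance, carrying a fixed sign vector from the hub around the cycles shows that $h_0,\ldots,h_{15}$ are balanced. In a no instance, take $f\in\mathbb R^{\Omega\times\Pi}$, let $f_u$ be its restriction to position $u$, and let $f_0$ be its restriction to the hub. Put $\mathcal E=\sum_t\|h_tf-f\|^2$. The triangle and Cauchy--Schwarz inequalities along the cycles give
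\[\|g_tf_0-f_0\|^2\le16L\|h_tf-f\|^2,\qquad\|f_u\|\le\|f_0\|+\sqrt{16L\mathcal E}.\]
The first bound and the gap imply $\|f_0\|^2\le16L\mathcal E$. The second then implies $\|f\|^2=O(L^2\mathcal E)$. The average $H=\frac1{16}\sum_{t=0}^{15}h_t$ satisfies
\[\|Hf\|^2=\|f\|^2-\frac1{256}\sum_{t<t'}\|h_tf-h_{t'}f\|^2\le\|f\|^2-\frac{\mathcal E}{256},\]
so $\|H\|\le1-\Omega(1/L^2)$. Choose $m=O(L^2)$ so that the tensor product of $m$ such averages has norm at most $1/2$.

Now take $m$ instances, distinguished by superscripts. Let $I=\{0,\ldots,15\}^m$ and $\Omega^*=(\Omega\times\Pi)^m\times I$. Let $h$ be the signed permutation of $\Omega^*$ that acts as $h^{(1)}_{t_1}\otimes\cdots\otimes h^{(m)}_{t_m}$ on the points with last component $(t_1,\ldots,t_m)$. Let $\mathcal G$ be the list consisting of the identity, $h$, and a constant number of fixed permutations of $I$ that define an expander on $I$.

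If all instances are yes instances, the product of their sign vectors shows that $\mathcal G$ is balanced. Suppose all are no instances. For $f\in\mathbb R^{\Omega^*}$, let $\bar f\in\mathbb R^{\Omega^*}$ be obtained by averaging over the last component. By the choice of $m$, we have $\langle h\bar f,\bar f\rangle\le\|\bar f\|^2/2$, and hence $\|h\bar f-\bar f\|\ge\|\bar f\|$. It follows that
\[\|f\|\le\|hf-f\|+3\|f-\bar f\|.\]
By expansion, $\|f-\bar f\|^2=O(\sum_{g\in\mathcal G}\|gf-f\|^2)$. So $\mathcal G$ has gap $\Omega(1)$.

The graph $G$ has vertex set $\Omega^*\times\{\pm1\}\times\Z_3$. Whenever $g\in\mathcal G$ maps $(\omega,s)$ to $(\omega',s')$, we join $(\omega,s,c)$ to $(\omega',-s',c+1)$ for each $c$. Ports are ordered by the element of $\mathcal G$ and the direction. This is a tripartite $D$-graph with $D=|\mathcal G|$. If $\phi$ is fixed by $\mathcal G$, then $(\omega,s,c)\mapsto s\phi(\omega)$ is a proper $2$-coloring, which proves part 1.

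For part 2, take a $2$-coloring of $G$ with $k$ monochromatic edges. The edges coming from the identity form a hexagon over each $\omega$. All but $k$ of these hexagons are properly colored, and on each of those the coloring has the form $s\phi(\omega)$. Extend $\phi$ arbitrarily to a sign vector. For $g\in\mathcal G$, each coordinate at which $g\phi$ and $\phi$ differ involves an exceptional hexagon or gives a monochromatic edge. So $\sum_g\|g\phi-\phi\|^2=O(k)$, and the gap gives $k=\Omega(|\Omega^*|)=\Omega(|E|)$.

For part 3, an edge of $G$ changes the $i$th position in $\Pi$ by at most one step. Within the $(L+1)$-neighborhood of $v$, that position stays in a ball of radius $L+1$. This ball is a tree. It contains at most one secret step, since secret steps are at least $4L-2$ apart. On $v$'s side of that step, the $i$th $\Omega$-component equals that of $v$. On the other side, the component and its contribution to the sign are given by a single value of the permutation on that step, or of its inverse.
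\end{proof}

\section{Embedding Based Estimates}\label{sec:embed}

Estimators in the style of \cite{CM07} embed the strings into $\ell_1$ and then sketch the resulting vectors. For this approach we can determine the loss up to a constant.

\begin{theorem}\label{thm:embed}
The least distortion of an embedding into $\ell_1$ of the binary strings of length at most $n$, under edit distance with block moves, is $\Theta(\log n)$.
\end{theorem}

The upper bound is proved in Appendix~\ref{app:upper}. For the lower bound, we represent each point of the plane by a document. The mismatches between two such documents will be evenly spread, so that only nearby points can share a long block. For two multisets of grid points of equal size, let $\EMD$ be the least total $\ell_1$ length of a perfect matching between them.

\begin{lemma}\label{lem:emd}
Let $M$ be a power of two. The $S$-point multisets of $\{0,\ldots,M-1\}^2$ under $\EMD$ embed with distortion $O(1)$ into binary strings of length $\poly(S,M)$ under $\Delta$.
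\end{lemma}

\begin{proof}
Let $R=200S$. For $0\le t<RM$, let $\theta_t$ be the number obtained by reversing the $\log_2M$ bits of $t\bmod M$. For a point $p=(p_1,p_2)$, let $w_p$ be the document whose $t$th letter is
\[\bigl(t,\ \mathbf 1[p_1>\theta_t],\ \mathbf 1[p_2>\theta_t]\bigr).\]
We name this letter by $t$ in binary followed by the two bits. A multiset $\mu$ gives the directory $A_\mu=\{w_p:p\in\mu\}$, and we map it to $\enc(A_\mu)$.

Fix $\mu\ne\nu$, and write $d=\EMD(\mu,\nu)\ge1$ and $\Delta=\Delta(\enc(A_\mu),\enc(A_\nu))$. The encodings of $w_p$ and $w_q$ differ in exactly $R\|p-q\|_1$ bits. Reordering the documents according to an optimal matching and then correcting bits gives $\Delta\le S+Rd\le2Rd$.

For the other direction, suppose $p\ne q$, and let $2^i$ be the least power of two that is at least $M/\|p-q\|_\infty$. As $t$ runs over $2^i$ consecutive values starting at a multiple of $2^i$, the threshold $\theta_t$ runs over all elements of $\{0,\ldots,M-1\}$ in one residue class modulo $M/2^i$. One of these thresholds separates $p$ from $q$. So if $w_p$ and $w_q$ agree on $\ell$ consecutive positions, then $\ell<2^{i+1}$, and hence $\ell\|p-q\|_1\le8M$.

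Take an optimal block matching of $A_\mu$ and $A_\nu$. Paired pieces occupy the same positions in their documents, because each letter records its position. For each $t$, the pairs covering position $t$ give a partial matching between $\mu$ and $\nu$. We can complete it at a cost of at most $2M$ per unpaired letter at that position. Summing over $t$ gives
\[RM\cdot d\le8M\cdot\delta(A_\mu,A_\nu).\]
By Lemma~\ref{lem:enc}, $9\Delta\ge Rd/8-6S-5\ge Rd/16$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:embed}]
We discretize as in \cite{NS07,GNS12}. By Theorems~\ref{thm:tc} and~\ref{thm:net}, the unit ball of $\mathrm{TC}_M$ has a $\kappa M^{-5}$-separated subset $\mathcal N$ with $c_1(\mathcal N)=\Omega(\log M)$.

Multiply its elements by $M^9$. Round their coordinates to integers, and adjust one coordinate to restore the zero sum. This moves each element by $O(M^3)$, while distinct elements are $\Omega(M^4)$ apart. For large $M$, all distances therefore change by at most a factor of two, and all coordinates have absolute value at most $2M^9$.

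Adding $2M^9$ to every coordinate gives multisets of $S=2M^{11}$ points whose earth mover distances equal these distances. By Lemma~\ref{lem:emd}, they embed with constant distortion into strings of length $\poly(M)$. Taking $M=n^{\Omega(1)}$ completes the proof.
\end{proof}

\section{Conclusion}

Edit distance with block moves has no short constant factor estimator of the kind that exists for Hamming distance, and interaction does not change this. For embeddings into $\ell_1$, a logarithmic loss is both necessary and sufficient. For general protocols with polylogarithmic communication, our lower bound of $\Omega(\sqrt{\log n/\log\log n})$ does not match the factor $O(\log n)$ obtained by sketching the embedding. The square root comes from using $O(L^2)$ instances in Lemma~\ref{lem:product}, and we do not know whether it can be removed. We have also made no attempt to optimize the exponent in Theorem~\ref{thm:main}, and it remains open whether a constant factor estimate needs nearly linear communication.

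\appendix

\section{Proofs for Block Matchings}\label{app:match}

\begin{proof}[Proof of Lemma~\ref{lem:delta}]
This is the standard cutting argument; compare \cite{IMS05,MM18}. Given a block matching, delete the unpaired letters of $a$, put its pieces in order with one move each, and insert the unpaired letters of $b$. Conversely, match $a$ with a copy of itself and apply the edits to the copy. A move splits at most three pairs. Any other edit adds at most one pair and two unpaired letters.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:enc}]
We first show that shared documents do not help:
\begin{equation}\label{eq:cancel}
\delta(A,B)\le\delta(A+F,B+F)\quad\text{for every directory }F.
\end{equation}
A block matching on the right defines a partial bijection $\pi$ between letter occurrences. Starting at a letter of $A$, apply $\pi$. Whenever we land in $F$, pass to the same letter in the first copy of $F$ and apply $\pi$ again. Since $\pi$ is injective, these paths are finite and disjoint. Each ends in $B$ or at an unpaired letter, so they define a partial bijection $\pi'$ from $A$ to $B$.

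Suppose the path from a letter $u$ never meets the last letter of a piece of $A+F$. Then the path from the next letter runs alongside it, and $\pi'$ sends the two letters to consecutive letters of one document. So $\pi'$ can be realized by cutting $A$ into at most as many pieces as $A+F$ had. Following paths backward shows that $\pi'$ leaves no more letters of $B$ unpaired than $\pi$ leaves in $B+F$. The cost of a matching is the number of pieces on the first side plus the number of unpaired letters on the second, so \eqref{eq:cancel} follows.

Let $a$ and $b$ be the sorted concatenations of $A+C$ and $B+C$, before binary encoding. Each is obtained by inserting documents into the sorted concatenation of $C$, at no more than $N$ places in total. Cutting that concatenation at these places gives a directory $F$ with $|F|\le N+1$. Now $a$ is a concatenation of $A+F$ and $b$ is a concatenation of $B+F$. Pairing each document of $F$ with itself proves the second statement of the lemma.

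Cutting a matching of $a$ and $b$ at all these document boundaries gives $\delta(A+F,B+F)\le\delta(a,b)+3N+2$.

Finally, take a matching of cost $k\le3\Delta+1$ between the binary encodings. The pattern $11$ occurs only at the start of a codeword. So the complete codewords inside two paired pieces correspond to each other, and we pair them as one block. On each side, at most $k$ codewords lie inside no paired piece, and we leave them unpaired. Hence $\delta(a,b)\le3k\le9\Delta+3$. Combining these bounds with \eqref{eq:cancel} proves the first statement.
\end{proof}

\section{Details of the Balance Problem}\label{app:balance}

We prove Lemma~\ref{lem:balance}. We first give a query lower bound, then lift it to communication, and then extract the hard distributions.

Take a graph $X=(V,E)$ from Theorem~\ref{thm:lps}, with girth $\gamma=\Omega(\log|V|)$. By Vizing's theorem, its edges split into $15$ matchings. An \emph{input} gives two bits $(y_e,y'_e)$ for each edge. It defines signed permutations $g_1,\ldots,g_{15}$ of $V$ as follows. On the endpoints of an edge $e$ in the $i$th matching, $g_i$ exchanges the two vertices if $y_e=1$, and flips the sign if $y'_e=1$. It fixes the vertices that the matching does not cover.

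\begin{lemma}\label{lem:query}
Deciding whether $g_1,\ldots,g_{15}$ are balanced or have gap $1$ requires $|V|^{\Omega(1)}$ randomized queries.
\end{lemma}

\begin{proof}
Let each vertex independently choose one of its $14$ edges. An edge is \emph{erased} if both endpoints choose it, and then we set $y_e=y'_e=0$. The erased edges form a matching. Draw $\phi\in\{\pm1\}^V$ uniformly. For every other edge $e=uv$, set $y_e=1$ and $(-1)^{y'_e}=\epsilon\,\phi(u)\phi(v)$. The choices $\epsilon=1$ and $\epsilon=-1$ give our two distributions.

If $\epsilon=1$, every $g_i$ fixes $\phi$. If $\epsilon=-1$, take any $f$ and put $\tilde f(v)=\phi(v)f(v)$. Then
\[\sum_i\|g_if-f\|^2=2\sum_{uv\text{ not erased}}(\tilde f(u)+\tilde f(v))^2\ge2(14-2\sqrt{13}-2)\|f\|^2\ge\|f\|^2.\]
Here we used the eigenvalue bound, and the fact that a matching contributes at most $2\|f\|^2$ to the sum over all edges.

Consider a deterministic algorithm making $s$ queries. When it queries an edge, we reveal both bits, and we \emph{expose} the two endpoints one at a time by revealing their choices. On any forest, the signs $\epsilon\,\phi(u)\phi(v)$ are uniform and independent. So the two cases can be coupled to agree until the queried edges that are not erased contain a cycle. It remains to bound the probability of that event.

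Suppose such a cycle is found. When its first vertex is exposed, the unexposed vertices form an arc with at least $\gamma-1$ vertices. Each later exposure within the arc splits it, and we follow the larger part. The first time this part has fewer than $\gamma/2-1$ vertices, it has at least $\gamma/4-1$. At that moment there is a path of fewer than $\gamma/2$ edges between two exposed vertices that has no erased edge, and whose interior consists of at least $\gamma/4-1$ unexposed vertices.

At any moment, the girth allows at most one path of fewer than $\gamma/2$ edges between two given vertices. If its interior is as above, the interior contains at least $\gamma/8-1$ disjoint edges. Conditioned on everything revealed so far, these are erased independently, each with probability $1/196$. A union bound over moments and pairs of exposed vertices shows that a cycle is found with probability at most
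\[(2s)^3(195/196)^{\gamma/8-1}.\]
A constant advantage therefore requires $s=2^{\Omega(\gamma)}=|V|^{\Omega(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Apply Theorem~\ref{thm:lift}. Alice holds vectors $u_e,u'_e\in\mathbb F_2^\beta$ and Bob holds $v_e,v'_e\in\mathbb F_2^\beta$, with $y_e=\langle u_e,v_e\rangle$ and $y'_e=\langle u'_e,v'_e\rangle$. The problem of Lemma~\ref{lem:query} then requires $|V|^{\Omega(1)}$ bits of communication.

Let $\Omega=V\times\mathbb F_2^\beta\times\mathbb F_2^\beta$. Consider a point $(x,w,w')$ whose vertex $x$ lies on an edge $e$ of the $i$th matching. Alice's map $\mathsf a_i$ adds $(u_e,u'_e)$ to $(w,w')$. Bob's map $\mathsf b_i$ moves $x$ to the other endpoint of $e$ if $\langle w,v_e\rangle=1$, and flips the sign if $\langle w',v'_e\rangle=1$. Both maps fix all other points.

Exchanging endpoints and flipping the sign are commuting involutions. So $\mathsf b_i\mathsf a_i\mathsf b_i\mathsf a_i$ restores $(w,w')$ and acts on the vertex and sign as $g_i$. Taking disjoint copies preserves both balance and gap. Thus \textsc{Balance} on $\Omega$ requires $|V|^{\Omega(1)}$ bits, where $|\Omega|=|V|^{O(1)}$. By the prime number theorem for arithmetic progressions, for every large $K$ we can choose $X$ so that $|\Omega|\le K$ and this lower bound is at least $K^{c_0}$.

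Now suppose that for every distribution on yes instances and every distribution on no instances, some protocol of cost $s$ has advantage at least $\eta$. By the minimax theorem, a single randomized protocol of cost $s$ accepts every yes instance with probability at least $\eta$ more than it accepts any no instance. Repeating it $O(1/\eta^2)$ times and comparing the number of acceptances with a threshold solves \textsc{Balance} with bounded error. Hence $s=\Omega(\eta^2K^{c_0})$, and the required distributions exist.
\end{proof}

\section{Details of the Embedding}\label{app:upper}

We prove the upper bound in Theorem~\ref{thm:embed}. Parse a string by alternating two kinds of rounds, as in \cite{Jez16}. A \emph{run round} groups each maximal run of equal symbols. A \emph{pair round} labels each possible symbol left or right, independently and uniformly, and groups each left symbol with an immediately following right symbol. All strings use the same labels. After either round, each group, including each singleton, becomes a new symbol that names its contents.

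Adjacent symbols differ after a run round, so the following pair round removes each boundary with probability $1/4$. Thus, for some $t=O(\log n)$, any two given strings have at most one symbol each after $t$ rounds, with probability at least $1/2$. Let $v_j(w)$ be the vector of symbol counts of $w$ after $j$ rounds, and put
\[F(a,b)=\sum_{j=0}^t\|v_j(a)-v_j(b)\|_1.\]
The expectation $\E F$ is an average of $\ell_1$ distances, and so is itself an $\ell_1$ distance. We compare it with $\Delta$.

Suppose $a\ne b$ and both strings have at most one symbol after round $t$. We build a block matching from the top down. At level $j$, the pieces not yet paired will be exactly the surplus symbols of each string, as counted by $v_j(a)-v_j(b)$.

To undo a pair round, split the surplus symbols into their parts and pair equal parts. To undo a run round, consider the surplus runs of each symbol. Repeatedly take one run from each side, and pair the shorter with a prefix of the longer. Each such pair eliminates at least one run. When one side has no runs left, split the remaining runs into single symbols.

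Either step creates at most $2\|v_j(a)-v_j(b)\|_1$ pairs, and the surplus letters at level $0$ stay unpaired. Hence $\Delta(a,b)\le\delta(a,b)\le2F(a,b)$ on this event, so $\E F(a,b)\ge\Delta(a,b)/4$.

For the other direction, we show that for all strings $u,w$ and all $j$,
\begin{equation}\label{eq:local}
\E\|v_j(uw)-v_j(u)-v_j(w)\|_1=O(1).
\end{equation}
We maintain the parses of $u$, $w$ and $uw$ in the forms $u'x$, $yw'$ and $u'zw'$, where $x,y,z$ are initially empty. Let $k=|x|+|y|+|z|$, which bounds the norm in \eqref{eq:local}.

Whether a round removes a boundary depends only on the two adjacent symbols. So only the groups containing the last symbol of $u'$ or the first symbol of $w'$ need to be transferred to $x$, $y$ and $z$. This increases $k$ by at most $4$ per round. A pair round also removes each of the at least $k-3$ boundaries inside $x$, $y$ and $z$ with probability $1/4$. Two rounds therefore take $\E k$ to at most $\frac34\E k+O(1)$, which proves \eqref{eq:local}.

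An edit cuts a string into at most four pieces, possibly adds or removes single letters, and concatenates the pieces again. By \eqref{eq:local}, it changes each $v_j$ by $O(1)$ in expectation. The triangle inequality now gives $\E F(a,b)=O(\log n)\cdot\Delta(a,b)$, which completes the proof. \qed

\end{document}
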